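# Grothendieck's theorem does not imply cotype 2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a separable Banach space that satisfies Grothendieck's theorem but does not have cotype 2. We also construct a reflexive space without cotype 2 into which every operator from a $C(K)$-space is 2-summing. In the positive direction, we prove that Maurey's extension property characterizes type 2, and that a complex space is UMD if it and its dual are analytic UMD. The last result answers Kouba's question on $H^1$-projective spaces.

## 1. Introduction

A Banach space $X$ is a *GT space* if every operator $X\to\ell_2$ is 1-summing. Examples are $L_1$ (Grothendieck), its quotients by reflexive subspaces (Kisliakov, Pisier), $L_1/H^1$ (Bourgain), Pisier's spaces [P1], and Kouba's $H^1$-projective spaces [K]. All of them have cotype 2, and the structure theory in [P2, Chapter 6] concerns "GT spaces of cotype 2". Whether the cotype assumption is redundant has remained open.

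Behind this is an older problem. Maurey [M1] proved that every space $X$ of cotype 2 has the following two properties.

* **(M)** Every operator from a $C(K)$-space into $X$ is 2-summing.
* **(M⁺)** For every $2<p<\infty$, every $p$-summing operator from any Banach space into $X$ is 2-summing.

Property (M) was studied in [DPR]. It follows from (M⁺), and it holds in every GT space. The question whether (M) implies cotype 2 is recorded as open in, for example, [CN1]. To my knowledge, the best previous results are these.

* For Banach lattices, (M) implies cotype 2 [DPR, M1].
* (M) implies the Orlicz property, which says that the identity is $(2,1)$-summing. The Orlicz property implies cotype $q$ for every $q>2$, and also weak cotype 2 (Junge [J]).
* Talagrand [T2] showed that the Orlicz property does not imply cotype 2, although the analogous implication holds for $q>2$. His counterexamples are lattices, so they fail (M) and are not GT spaces.

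Our main theorem answers both questions negatively.

**Theorem 1.** *Over either scalar field:*

1. *There is a reflexive space $X$, an $\ell_2$-sum of finite-dimensional spaces, that satisfies (M) and (M⁺) but does not have cotype 2.*
2. *There is a separable GT space $Y$ that does not have cotype 2. Moreover, $Y$ satisfies (M⁺), and $Y^*$ is a GT space of cotype 2.*

A space $Z$ has the *Maurey extension property* if every operator from a subspace of $Z$ into a space of cotype 2 extends to $Z$. Maurey [M2] proved in 1974 that type 2 implies this property. The converse is the Maurey extension problem. Milman and Pisier [MP] obtained weak type 2. Casazza and Nielsen [CN2] proved that $Z^*$ must satisfy (M), and deduced type 2 under extra assumptions such as the Gordon–Lewis property. Theorem 1 shows that (M) for $Z^*$ is not enough by itself. The converse is nevertheless true.

**Theorem 2.** *A Banach space with the Maurey extension property has type 2.*

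We make no claim about the weaker property in which only Hilbert targets are allowed.

Finally, Kouba [K, §6] observed that if $X$ and $X^*$ are $H^1$-projective and $X$ has the approximation property, then $\dim X<\infty$. He asked whether the approximation property can be removed. The recent cotype–cotype theorem [O] also assumes this property, and Pisier's spaces show that the GT and cotype conditions alone cannot settle his question.

**Theorem 3.** *A complex Banach space $X$ is UMD if and only if both $X$ and $X^*$ are analytic UMD. Consequently, if $X$ and $X^*$ are both $H^1$-projective, then $X$ is finite-dimensional.*

Sections 3–5 prove Theorem 1. Sections 6 and 7 prove Theorems 2 and 3, independently of that construction.

## 2. Notation

Standard facts on summing operators, K-convexity and UMD spaces can be found in [DJT, HNVW, P2]. Scalars are real in Sections 2–6. The complex case of Theorem 1 follows by complexification, since all the properties involved pass to $X\oplus X$ and then to complex-linear operators.

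We write $|\cdot|$ for Euclidean norms, $\|\cdot\|_{S_1}$ and $\|\cdot\|_{S_2}$ for the trace and Hilbert–Schmidt norms, and $g$ for a standard Gaussian vector. Let $u:H\to X$, where $H$ is a finite-dimensional Euclidean space. Put
$$\ell(u)=(\mathbb E\|ug\|^2)^{1/2},\qquad \alpha_p(u)=\sup_\zeta(\mathbb E\|u\zeta\|^2)^{1/2}\quad(p\ge2).$$
The supremum is over *$p$-admissible* $\zeta$, meaning symmetric random vectors with $\|\langle\zeta,h\rangle\|_{L_p}\le|h|$ for all $h\in H$. Gaussian moment estimates and Pietsch domination give
$$\ell(u)\le\sqrt p\,\alpha_p(u),\qquad \alpha_p(u)\le\pi_p(u)\le\pi_2(u).\tag{1}$$
None of these norms increases when $u$ is composed on the right with a contraction.

Recall that $\pi_2(u)$ is the supremum of $(\sum_i\|uae_i\|^2)^{1/2}$ over contractions $a:\ell_2^k\to H$. A space has cotype 2 exactly when $\pi_2(u)\le C\ell(u)$ for all such $u$. In $L_1$ we have $\pi_2(u)\le2\,\mathbb E\|ug\|$. Hence $\pi_2(u)\le2\ell(u)$ in $\ell_2(\ell_1)$.

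## 3. The finite-dimensional construction

**Proposition 4.** *For all integers $m,k\ge1$ there is a finite-dimensional normed space $X(m,k)$ such that, for operators into $X(m,k)$:*

1. *some $W\ne0$ satisfies $\pi_2(W)\ge\frac14\sqrt m\,\ell(W)$;*
2. *$\pi_2(u)\le8\ell(u)$ whenever $\operatorname{rank}u\le k$;*
3. *$\pi_2(u)\le16\sqrt p\,\alpha_p(u)$ for every $u$ and every even $p\le2m$.*

The space consists of $m$ Euclidean blocks of very different dimensions. Each block contains random vectors indexed by the same set of labels. In the norm, contributions with the same label add in $\ell_1$, and contributions with different labels add in $\ell_2$. A Gaussian vector is almost orthogonal to all the labelled vectors, which destroys cotype 2. The summing estimates survive because each label can cause difficulty in only one block.

### 3.1. Random vectors

Let $R$ be an integer, sufficiently large in terms of $m$ and $k$. For $1\le s\le m$ set
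$$r_1=R,\qquad r_{s+1}=r_s^{13},\qquad n_s=r_s^6,\qquad \eta_s=r_s^{-2}.$$
Put $d=\sum_{s\le m}n_s$ and $N=d^{2m+1}$. Then $\log N=O_m(\log R)$ and $N\ge r_{m+1}$.

Write $x=(x_s)_{s\le m}$ for vectors in $\mathbb R^d=\bigoplus_s\mathbb R^{n_s}$. Given $\xi_1,\dots,\xi_N\in\{-1,1\}^d$, define unit vectors $t_{l,s}=n_s^{-1/2}\xi_{l,s}\in\mathbb R^{n_s}$.

**Lemma 5.** *The $\xi_l$ can be chosen with the following properties.*

**(a)** *$|\langle t_{l,s},t_{l',s}\rangle|\le\eta_s$ for all $s$ and $l\ne l'$.*

**(b)** *For every $s$ and every orthogonal projection $P$ on $\mathbb R^{n_s}$, there is $B\subset[N]$ with $|B|\le2n_s^2$ such that*
$$\Big|\langle Pt_{l,s},t_{l',s}\rangle-\delta_{ll'}\frac{\operatorname{tr}P}{n_s}\Big|\le\eta_s\qquad(l,l'\notin B).$$

**(c)** *The matrix $\Gamma=\frac1N\sum_l\xi_l\otimes\xi_l$ satisfies $\frac12I\le\Gamma\le\frac32I$. For every even $p\le2m$,*
$$\Big(\frac1N\sum_l\langle\xi_l,h\rangle^p\Big)^{1/p}\le2\sqrt p\,|h|\qquad(h\in\mathbb R^d).$$

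*Proof.* Choose the $\xi_l$ independently and uniformly. We show that each property holds with probability tending to 1 as $R\to\infty$.

For (a), Hoeffding's inequality bounds the failure probability by $\sum_s2N^2e^{-r_s^2/2}$.

For (b), fix $s$ and drop it from the notation. The orthogonal projections have an $\eta/4$-net in operator norm of cardinality at most $(9/\eta)^{n^2}$. For $P'$ in the net, call a set $\{l,l'\}$ *bad* if the expression in (b), with $P'$ in place of $P$, exceeds $\eta/2$. We allow $l=l'$.

A given set is bad with probability at most $2e^{-c\eta^2n}$. For $l\ne l'$ this is Hoeffding's inequality, conditionally on $t_l$. For $l=l'$ it is the Hanson–Wright inequality [RV], since $\|P'\|\le1$ and $\|P'\|_{S_2}^2\le n$. Disjoint sets give independent events. So the probability that some $P'$ in the net has $n^2$ pairwise disjoint bad sets is at most
$$\big(18N^2\eta^{-1}e^{-c\eta^2n}\big)^{n^2}=\big(18N^2r^2e^{-cr^2}\big)^{n^2},$$
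which tends to 0.

Outside this event, take any $P$ and a net point $P'$ within $\eta/4$ of it. Let $B$ be the union of a maximal disjoint family of bad sets for $P'$. Then $|B|\le2n^2$, and every bad set meets $B$. Replacing $P'$ by $P$ changes the expression in (b) by at most $\eta/2$. This proves (b).

For (c), let $\varepsilon$ be a uniform sign vector. In the Euclidean norm on $p$-tensors,
$$\mathbb E\Big|\frac1N\sum_l\xi_l^{\otimes p}-\mathbb E\,\varepsilon^{\otimes p}\Big|^2\le\frac{d^p}N\le\frac1d .$$
So with probability at least $1-4m/d$, for all even $p\le2m$ and all $h$, the average of $\langle\xi_l,h\rangle^p$ differs from $\mathbb E\langle\varepsilon,h\rangle^p$ by at most $|h|^p/2$. The case $p=2$ gives the bounds on $\Gamma$. Khintchine's inequality gives the moment bound. ∎

Fix such vectors, and define $T_s:\mathbb R^N\to\mathbb R^{n_s}$ by $T_se_l=t_{l,s}$. Call a vector *$r$-sparse* if it has at most $r$ nonzero coordinates. By (a),
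$$|T_sb|^2\le|b|^2+\eta_s\|b\|_1^2\le2|b|^2\qquad\text{if $b$ is $r_s$-sparse}.\tag{2}$$

**Lemma 6.** *Let $(b^i)_{i\in I}$ be finitely many $r_s$-sparse vectors with*
$$\sum_i|b^i|^2\le1,\qquad \sum_ib^i(l)^2\le\frac1{r_{s+1}}\quad\text{for every }l.$$
*Then every $v:\ell_2^I\to\mathbb R^{n_s}$ satisfies*
$$\sum_i\langle T_sb^i,ve_i\rangle\le6r_s^{-1/2}\|v\|_{S_2}+2n_s^{-1/2}\|v\|_{S_1}.$$

*Proof.* Define $V$ by $Ve_i=T_sb^i$. Let $P$ be the spectral projection of $VV^*$ for $(4/n_s,\infty)$, and put $\rho=\operatorname{tr}P/n_s$. Then
$$\|(I-P)V\|\le2n_s^{-1/2},\qquad\|PV\|_{S_2}\ge2\sqrt\rho.$$
Let $B$ be given by (b). By (b) and (2), respectively,
$$\sum_i|PT_s(1_{B^c}b^i)|^2\le\rho+\eta_s\sum_i\|b^i\|_1^2\le\rho+\frac1{r_s},$$
$$\sum_i|T_s(1_Bb^i)|^2\le\frac{2|B|}{r_{s+1}}\le\frac4{r_s}.$$
Hence
$$\|PV\|_{S_2}\le\sqrt\rho+3r_s^{-1/2}\le\tfrac12\|PV\|_{S_2}+3r_s^{-1/2},$$
so $\|PV\|_{S_2}\le6r_s^{-1/2}$. Now pair $V=PV+(I-P)V$ with $v$. ∎

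### 3.2. The norm

For $F=(F_1,\dots,F_m)$ with $F_s\subset[N]$ and $|F_s|\le r_s$, put
$$q_F(x)=\Bigg(\sum_{l=1}^N\Big(\sum_{s:\,l\in F_s}|\langle x_s,t_{l,s}\rangle|\Big)^2\Bigg)^{1/2},\qquad q(x)=\max_Fq_F(x).$$
Let $X(m,k)$ be $\mathbb R^d$ with the norm
$$\|x\|=\max\{|x|,q(x)\}.$$
Taking every $F_s=\{l\}$ gives
$$\|x\|\ge\sum_s\langle x_s,t_{l,s}\rangle\qquad(l\le N).\tag{3}$$
For $u:H\to X(m,k)$, let $u_s:H\to\mathbb R^{n_s}$ be its components. Schatten norms refer to the Euclidean structures, so $\|u\|_{S_2}\le\ell(u)$.

**Lemma 7.** *Every $u:H\to X(m,k)$ satisfies*
$$\pi_2(u)\le6\ell(u)+2\sum_sn_s^{-1/2}\|u_s\|_{S_1}.$$

*Proof.* The right side does not increase when $u$ is composed with a contraction. So it suffices to bound $(\sum_i\|x^i\|^2)^{1/2}$, where $x^i=ue_i$ for an orthonormal basis $(e_i)$. We have $(\sum_i|x^i|^2)^{1/2}\le\ell(u)$, and it remains to treat $q$.

By the duality between $\ell_2(\ell_1)$ and $\ell_2(\ell_\infty)$, there are $r_s$-sparse vectors $c_s^i\in\mathbb R^N$ such that
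$$\Big(\sum_iq(x^i)^2\Big)^{1/2}=\sum_{i,s}\langle T_sc_s^i,x_s^i\rangle,\tag{4}$$
and such that the weights $w_l=\sum_i\max_sc_s^i(l)^2$ satisfy $\sum_lw_l\le1$.

Order the labels by decreasing weight. For $s\le m+1$, let $F_s$ consist of the first $r_s$ labels. Split each $c_s^i$ into its restrictions to
$$F_s,\qquad F_{s+1}\setminus F_s,\qquad[N]\setminus F_{s+1}.$$
This splits (4) into three sums.

*First sum.* By Cauchy–Schwarz it is at most $(\sum_iq_F(x^i)^2)^{1/2}$, where $F=(F_s)_{s\le m}$ does not depend on $i$. The seminorm $q_F$ is induced by a linear contraction from $X(m,k)$ into $\ell_2(\ell_1)$. So this sum is at most $2\ell(u)$.

*Second sum.* The sets $F_{s+1}\setminus F_s$ are disjoint. By (2),
$$\sum_{i,s}|T_s(1_{F_{s+1}\setminus F_s}c_s^i)|^2\le2\sum_s\sum_{l\in F_{s+1}\setminus F_s}w_l\le2.$$
So this sum is at most $\sqrt2\,\|u\|_{S_2}\le2\ell(u)$.

*Third sum.* Outside $F_{s+1}$ we have $w_l\le1/r_{s+1}$, so Lemma 6 applies for each $s$. For large $R$ we have $36\sum_sr_s^{-1}\le1$. This sum is therefore at most
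$$\ell(u)+2\sum_sn_s^{-1/2}\|u_s\|_{S_1}.$$
Adding the estimates proves the lemma. ∎

### 3.3. Proof of Proposition 4

**(1)** Define $W:\ell_2^d\to X(m,k)$ by $Wx=(n_s^{-1/2}x_s)_s$. By (3), $\|W\xi_l\|\ge m$ for every $l$. By (c), the family $(N^{-1/2}\xi_l)_l$ has weak $\ell_2$-norm at most 2. Thus $\pi_2(W)\ge m/2$.

On the other hand, $\mathbb E|Wg|^2=m$ and
$$q(Wg)\le\sum_s\sqrt{r_s/n_s}\,\max_l|\langle g_s,t_{l,s}\rangle|.$$
The right side has $L_2$-norm at most $C\sum_s(r_s\log N/n_s)^{1/2}$, which is at most 1 for large $R$. Hence $\ell(W)\le2\sqrt m$.

**(2)** If $\operatorname{rank}u\le k$ and $R$ is large, then
$$\sum_sn_s^{-1/2}\|u_s\|_{S_1}\le\sum_s\sqrt{k/n_s}\,\|u_s\|_{S_2}\le\ell(u).$$
Apply Lemma 7.

**(3)** Let $\Pi_s$ be the orthogonal projection of $H$ onto $\sum_{j\le s}\operatorname{ran}u_j^*$. Put $\Pi_0=0$ and $\Delta_s=\Pi_s-\Pi_{s-1}$. Then
$$u_s=u_s\Pi_{s-1}+u_s\Delta_s.$$
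For $s\ge2$ we have $\operatorname{rank}\Pi_{s-1}\le2n_{s-1}$. So, for large $R$,
$$\sum_sn_s^{-1/2}\|u_s\Pi_{s-1}\|_{S_1}\le\sum_{s\ge2}\sqrt{2n_{s-1}/n_s}\,\|u_s\|_{S_2}\le\ell(u).\tag{5}$$

Choose contractions $O_s:\mathbb R^{n_s}\to\operatorname{ran}\Delta_s$ with $\operatorname{tr}(u_sO_s)=\|u_s\Delta_s\|_{S_1}$. Their ranges are orthogonal, so $Ox=\sum_sO_sx_s$ defines a contraction $\ell_2^d\to H$.

Let $\zeta=\pm O\Gamma^{-1}\xi_l$, where the sign and the label $l$ are independent and uniform. By (c), $\zeta/(4\sqrt p)$ is $p$-admissible. Using (3) and $\frac1N\sum_l(\Gamma^{-1}\xi_l)\otimes\xi_l=I$, we obtain
$$4\sqrt p\,\alpha_p(u)\ge\frac1N\sum_{l,s}\langle u_sO\Gamma^{-1}\xi_l,t_{l,s}\rangle=\sum_sn_s^{-1/2}\operatorname{tr}(u_sO_s)=\sum_sn_s^{-1/2}\|u_s\Delta_s\|_{S_1}.$$
Together with Lemma 7, (5) and (1), this gives
$$\pi_2(u)\le8\ell(u)+8\sqrt p\,\alpha_p(u)\le16\sqrt p\,\alpha_p(u).\qquad∎$$

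## 4. The reflexive example

Define inductively $X_m=X(m,k_m)$, where $k_m=1+\sum_{j<m}\dim X_j$. Let
$$X=\Big(\bigoplus_mX_m\Big)_{\ell_2}.$$
This space is reflexive. By Proposition 4(1), it does not have cotype 2.

Fix an even $p$. There is a constant $A_p$ such that $\pi_2\le A_p\alpha_p$ for operators into any $X_m$. For $2m\ge p$ this is Proposition 4(3). The finitely many remaining spaces have cotype 2, and (1) applies to them.

Let $u:H\to X$ have components $u^m:H\to X_m$. As before, let $\Pi_m$ project onto $\sum_{j\le m}\operatorname{ran}(u^j)^*$, and put $\Delta_m=\Pi_m-\Pi_{m-1}$. Only finitely many $\Delta_m$ are nonzero. Since $\operatorname{rank}\Pi_{m-1}\le k_m$, Proposition 4(2) gives
$$\pi_2(u^m)\le8\ell(u^m)+A_p\alpha_p(u^m\Delta_m).$$
Taking $\ell_2$-sums,
$$\pi_2(u)\le8\ell(u)+A_p\Big(\sum_m\alpha_p(u^m\Delta_m)^2\Big)^{1/2}.\tag{6}$$

Let $\zeta_m$ be independent $p$-admissible vectors with values in $\operatorname{ran}\Delta_m$, and put $\zeta=\sum_m\zeta_m$. By symmetry and the inequalities of Khintchine and Minkowski,
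$$\|\langle\zeta,h\rangle\|_{L_p}\le\sqrt p\Big(\sum_m|\Delta_mh|^2\Big)^{1/2}\le\sqrt p\,|h|.$$
By Jensen's inequality,
$$\sum_m\mathbb E\|u^m\zeta_m\|^2\le\sum_m\mathbb E\|u^m\zeta\|^2=\mathbb E\|u\zeta\|^2\le p\,\alpha_p(u)^2.$$
Take the supremum over the $\zeta_m$. With (6) and (1), this gives
$$\pi_2(u)\le C_p\pi_p(u)\qquad\text{for all }u:H\to X.\tag{7}$$

*Any space satisfying (7) for all even $p$ has (M⁺) and (M).* Property (M⁺) follows because $\pi_2(T)$ is the supremum of $\pi_2(Ta)$ over contractions $a$ with finite-dimensional Euclidean domain.

For (M) we use the usual extrapolation argument. Let $T:\ell_\infty^n\to X$, and let $\mu$ be a Pietsch measure on $[n]$ for $\pi_2(T)$. Splitting $f$ according to whether $|f|\le\lambda$ gives
$$\|Tf\|\le\lambda\|T\|+\lambda^{-1}\pi_2(T)\|f\|_{L_4(\mu)}^2.$$
Optimizing in $\lambda$, we get $\pi_4(T)\le2(\|T\|\pi_2(T))^{1/2}$. Since $\pi_2(T)\le C_4\pi_4(T)$, it follows that $\pi_2(T)\le4C_4^2\|T\|$. Every finite-dimensional subspace of $C(K)$ lies in an almost isometric copy of some $\ell_\infty^n$, so (M) follows.

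This proves Theorem 1(1). ∎

## 5. Embedding in a GT space

We use Pisier's amalgamation construction [P1]. His embedding theorem assumes cotype 2, so we prove the relative estimate needed here. Write $e(u)=\mathbb E\|ug\|$. The following lifting lemma is a known form of the Kisliakov–Pisier theorem; see [P2].

**Lemma 8.** *There is an absolute constant $K_0\ge1$ with the following property. If $S\subset L_1$ is isometric to $\ell_2^n$, then every $a:\ell_2^k\to L_1/S$ has a linear lifting $b:\ell_2^k\to L_1$ with $e(b)\le K_0e(a)$.*

*Proof.* The problem is finite-dimensional, so we may choose an odd measurable lifting $f(g)$ of $ag$ with $\|f(g)\|=\|ag\|$. Define $be_i=\mathbb E\,g_if(g)$. Then $b$ lifts $a$. The function $h=f-bg$ takes values in $S$ and has only Hermite components of degree at least 3.

Let $U$ be the Mehler operator that multiplies degree $j$ by $2^{-j}$. It is contractive on Banach-valued $L_2$. Since $S$ is a Hilbert space, $\|Uh\|_2\le\|h\|_2/8$. From $bg/2=Uf-Uh$ we get
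$$\ell(b)/2\le\ell(a)+(\ell(a)+\ell(b))/8.$$
Thus $\ell(b)\le3\ell(a)$. The equivalence of Gaussian moments finishes the proof. ∎

**One step.** Put $\delta=1/(2K_0+2)$. Let $E$ be a Banach space, let $v:\ell_2^n\to E$ have norm at most $\delta$, and let $j:\ell_2^n\to L_1$ be the Gaussian isometric embedding. Set
$$E'=(E\oplus_1L_1)/\{(vh,-jh):h\in\ell_2^n\}.$$
Since $\|x+vh\|+|h|\ge\|x\|$, the space $E$ embeds isometrically in $E'$. The natural contraction $Q:L_1\to E'$ satisfies $Qj=v$.

**Lemma 9.** *For every $u:\ell_2^k\to E'$ there is $u':\ell_2^k\to E$ with*
$$\pi_2(u-u')\le4K_0\big(e(u)-e(u')\big).$$

*Proof.* The subspace by which we divide is finite-dimensional. So we can choose measurable $x(g)\in E$ and $z(g)\in L_1$ with
$$ug=x(g)+Qz(g),\qquad\|ug\|=\|x(g)\|+\|z(g)\|.$$
Let $S=\operatorname{ran}j$. Composing $u$ with the natural map $E'\to L_1/S$ gives the linear map $g\mapsto z(g)+S$. By Lemma 8 it has a linear lifting $b$ with $e(b)\le K_0\mathbb E\|z\|$. Hence $z(g)-bg=jh(g)$ for some function $h$ with $\mathbb E|h|\le(K_0+1)\mathbb E\|z\|$.

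Put $u'=u-Qb$. Then $u'g=x(g)+vh(g)\in E$, and
$$e(u')\le\mathbb E\|x\|+\tfrac12\mathbb E\|z\|=e(u)-\tfrac12\mathbb E\|z\|.$$
Finally, $\pi_2(u-u')\le\pi_2(b)\le2e(b)\le2K_0\mathbb E\|z\|$. ∎

**Proof of Theorem 1(2).** Start with $E_0=X$, the space of Section 4, and iterate this step to obtain separable spaces $E_0\subset E_1\subset\cdots$. By a diagonal enumeration, arrange that for all $n$ and $i$ the operators $v$ used include a dense subset of the $\delta$-ball of $\mathcal L(\ell_2^n,E_i)$. Let $Y$ be the completion of $\bigcup_iE_i$. It contains $X$, so it does not have cotype 2.

*$Y$ has (M⁺) and (M).* Let $u:\ell_2^k\to E_i$. Applying Lemma 9 repeatedly and telescoping, we find $u':\ell_2^k\to X$ with $\pi_2(u-u')\le4K_0e(u)$. By (7) and (1),
$$\begin{aligned}\pi_2(u)&\le C_p\pi_p(u')+\pi_2(u-u')\\&\le C_p\pi_p(u)+(C_p+1)\pi_2(u-u')\le C_p'\pi_p(u).\end{aligned}$$
The constant does not depend on $i$. By density, (7) holds in $Y$.

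*$Y$ is a GT space.* Let $T:Y\to\ell_2$. The operators $v=Qj$, with $Q:L_1\to Y$ a contraction, include a dense subset of the $\delta$-ball of $\mathcal L(\ell_2^n,Y)$. For them, Grothendieck's theorem gives $\pi_2(Tv)\le\pi_1(TQ)\le K_G\|T\|$. Hence $\pi_2(T)\le K_G\|T\|/\delta$.

For every contraction $a:\ell_\infty^n\to Y$, Pietsch's composition inequality and (M) now give
$$\sum_i|Tae_i|\le\pi_1(Ta)\le\pi_2(T)\pi_2(a)\le C\|T\|.$$
This says that $T$ is 1-summing.

*$Y^*$ is a GT space of cotype 2.* Let $u:\ell_2^n\to Y^*$, and let $v=Qj$ be as above. Since $je_i=\sqrt{\pi/2}\,g_i$ and $L_1(Y^*)=L_1\widehat\otimes Y^*$,
$$\Big|\sum_i\langle ue_i,ve_i\rangle\Big|\le2e(u).$$
By density and trace duality, the nuclear norm of $u$ is at most $C\ell(u)$. In particular, $Y^*$ has cotype 2.

For $T:Y^*\to\ell_2$, a contraction $a:\ell_2^n\to Y^*$, and any $b:\ell_2^n\to\ell_2^n$, we also get
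$$\|Tab\|_{S_1}\le C\|T\|\ell(ab)\le C\|T\|\|b\|_{S_2}.$$
Hence $\|Ta\|_{S_2}\le C\|T\|$, and $T$ is 2-summing. Since $Y^*$ has (M), the preceding composition argument shows that $T$ is 1-summing. ∎

## 6. The Maurey extension problem

We use three known results.

* **Casazza–Nielsen [CN2].** If $Z$ has the Maurey extension property, every operator from an $L_\infty$-space into $Z^*$ is 2-summing.
* **Pisier [P3].** A space $Z$ not containing $\ell_1^n$'s uniformly is K-convex. In Gaussian form, every $u:\ell_2^n\to Z$ then admits $v:Z\to\ell_2^n$ with $\operatorname{tr}(vu)=\ell(u)$ and $\ell(v^*)\le C_Z$.
* **Talagrand's majorizing measure theorem [T1].** For bounded $D\subset\mathbb R^n$ there are sets $A_k\subset\mathbb R^n$, with $|A_k|\le2^{2^k}$, such that
$$\sup_{x\in D}\sum_{k\ge0}2^{k/2}\operatorname{dist}(x,A_k)\le C\,\mathbb E\sup_{x\in D}\langle x,g\rangle.$$

The idea is to apply a low-$M^*$ estimate at all dyadic scales simultaneously. The proof also works over $\mathbb C$, with complex subspaces and Gaussians.

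**Proof of Theorem 2.** Let $Z$ have the Maurey extension property. Constants may depend on $Z$.

For a fixed target of cotype 2, operators on finite-dimensional subspaces extend with a uniform constant. Suppose not. Then no constant works for the subspaces of any finite-codimensional subspace either, since operators of bounded rank extend with a bounded constant. Mazur's construction gives subspaces $G_k$ forming a finite-dimensional decomposition of their closed span, and norm-one operators $T_k$ on $G_k$ with no extension of norm at most $4^k$. If $P_k$ are the coordinate projections, then $\sum_k2^{-k}T_kP_k$ has no bounded extension, a contradiction.

It follows that $Z$ does not contain $\ell_1^n$'s uniformly, because those spaces have badly complemented Euclidean subspaces. So $Z$ is K-convex.

Let $\sum_{i\le n}\|z_i\|^2\le1$ and $ue_i=z_i$. We must bound $\ell(u)$. Adding zero vectors, assume that $n+1$ is a power of 2. Choose $v$ as in Pisier's theorem. After composing $u$ and $v$ with orthogonal maps, which preserves the law of $ug$, we may assume
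$$vu=\Lambda=\operatorname{diag}(\lambda_1\ge\dots\ge\lambda_n\ge0).$$
Then $\sum_i\lambda_i=\ell(u)$ and $\lambda_1\le\|v\|\|u\|\le C$. Put $\lambda_i=0$ for $i>n$.

Split $[n]$ into the blocks $I_s=[2^s,2^{s+1})$, and write $x_s$ for the restriction of $x$ to $I_s$. Take Talagrand's sets $A_k$ for $D=v(B_Z)$, whose Gaussian width is $\mathbb E\|v^*g\|\le C$.

For fixed $y$, a random half-dimensional subspace $H_s\subset\mathbb R^{I_s}$ satisfies
$$|y_s|\le2\operatorname{dist}(y_s,H_s)$$
with probability at least $1-2e^{-c2^s}$. Hence there is an absolute $s_0\ge1$ such that, for each $s\ge s_0$, we can choose one $H_s$ that works for all $y\in A_{s-s_0}$. If $x_s\in H_s$, comparison with a nearest such $y$ gives $|x_s|\le3\operatorname{dist}(x,A_{s-s_0})$. Consequently,
$$\sum_{s\ge s_0}2^{s/2}|(vz)_s|\le C\|z\|\quad\text{if }(vz)_s\in H_s\text{ for all }s\ge s_0.\tag{8}$$

Let $a$ be the orthogonal projection onto $\bigoplus_{s\ge s_0}\{h\in\mathbb R^{I_s}:\Lambda h\in H_s\}$. The $s$-th summand has dimension at least $2^{s-1}$. By (8),
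$$Sz=\big(2^{s/2}(vz)_s\big)_{s\ge s_0}$$
defines an operator of norm at most $C$ from $\operatorname{ran}(ua)$ into $\ell_1(\ell_2)$. Embed $\ell_1(\ell_2)$ isometrically in $L_1$, and extend $S$ to $\widetilde S:Z\to L_1$ with $\|\widetilde S\|\le C$. Then
$$c\sum_{s\ge s_0}2^s\lambda_{2^{s+1}}\le\mathbb E\|Suag\|\le\mathbb E\|\widetilde Sug\|\le\int\Big(\sum_i|\widetilde Sz_i|^2\Big)^{1/2}.$$
The last integral equals $\sum_i\langle z_i,\widetilde S^*\varphi_i\rangle$ for suitable functions with $\sum_i|\varphi_i|^2\le1$. It is therefore at most $\pi_2(\widetilde S^*)$, which is at most $C$ by the Casazza–Nielsen theorem. Finally,
$$\ell(u)=\sum_i\lambda_i\le2^{s_0+1}\lambda_1+\sum_{s\ge s_0}2^{s+1}\lambda_{2^{s+1}}\le C.\qquad∎$$

## 7. Analytic UMD and Kouba's question

The *time* of a nonzero frequency in $\mathbb Z^M$ is the index of its last nonzero coordinate. The frequency is *positive* or *negative* according to the sign of that coordinate. Hardy martingales correspond to functions on $\mathbb T^M$ with no negative frequencies. Let $D_A$ be the Fourier projection onto the frequencies whose time lies in $A$.

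A complex space $X$ is *analytic UMD* if there is $\beta$ such that
$$\|D_Af\|_2\le\beta\|f\|_2$$
for all $M$, all $A$, and all $X$-valued polynomials $f$ with no negative frequencies. Conjugating the variables gives the same inequality when $f$ has no positive frequencies. By Garling [G1], replacing $L_2$ by $L_1$ gives the same class, which is called U.H.M.D. in [K].

**Proof of Theorem 3.** UMD passes to duals and implies analytic UMD. Conversely, suppose that $X$ and $X^*$ are analytic UMD, both with constant $\beta$.

*Step 1: a Stein-type inequality.* We interlace two sets of variables, as in Bourgain's proof of Stein's inequality and its analytic version in [Q]. Order the coordinates of $\mathbb T^{2n}$ as $\omega_1,z_1,\dots,\omega_n,z_n$. For an $X$-valued polynomial $F$, put
$$F_k(\omega)=\int F(\omega,z)\bar z_k\,dz.$$
Let $\mathbb E_k$ be conditional expectation given $\omega_1,\dots,\omega_k$. Let $\kappa_n$ be the norm of $f\mapsto\sum_kz_k\int f\bar z_k$ on $L_2(\mathbb T^n;X)$. By Cauchy–Schwarz, $\kappa_n\le\sqrt n$. We claim that
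$$\Big\|\sum_kz_k\mathbb E_kF_k\Big\|_2\le\beta^2\kappa_n\|F\|_2.\tag{9}$$

Let $A$ be the set of $z$-times, and let $\mathcal N$ be the space of $X$-valued polynomials having only negative frequencies. A norm-one functional on $L_2(X)$ that annihilates $\mathcal N$ is the pointwise limit of its Fejér means. These are $X^*$-valued polynomials $\varphi$ with $\|\varphi\|_2\le1$ and no positive frequencies. For them,
$$\Big|\int\langle\varphi,D_AF\rangle\Big|=\Big|\int\langle D_A\varphi,F\rangle\Big|\le\beta\|F\|_2.$$
By Hahn–Banach, $\operatorname{dist}(D_AF,\mathcal N)\le\beta\|F\|_2$.

Let $G=D_AF+B$ with $B\in\mathcal N$. Then $G_k=\mathbb E_kF_k+B_k$. Every frequency of $B_k$ is negative, with its time at some $\omega_j$, $j>k$. So $\Phi=\sum_k\bar z_kG_k$ has only negative frequencies, and $D_A\Phi=\sum_k\bar z_k\mathbb E_kF_k$. Since conjugating $z$ preserves Haar measure,
$$\Big\|\sum_kz_k\mathbb E_kF_k\Big\|_2\le\beta\|\Phi\|_2=\beta\Big\|\sum_kz_kG_k\Big\|_2\le\beta\kappa_n\|G\|_2.$$
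Taking the infimum over $B$ proves (9).

*Step 2: $X$ is K-convex.* Otherwise, by Pisier's theorem, $L_1$ is finitely representable in $X$. Then (9) holds for $L_1$-valued polynomials with constant $\beta^2\sqrt n$.

Let $J$ be the right half-circle, and choose a Fejér kernel $\psi$ with $\int_J\psi\ge1-1/(2n)$. Put $R_k(a)=\prod_{j\le k}\psi(a_j)$. Define a polynomial with values in $L_1(\mathbb T^n\times\mathbb T^n)$ by
$$F(\omega,z)(a,b)=R_n(\omega a)\prod_j\big(1+\operatorname{Re}(z_jb_j)\big).$$
It has norm 1 at every point, and $\mathbb E_kF_k=\frac12b_kR_k(\omega a)$. The left side of (9) therefore equals
$$\frac12\iint\Big|\sum_kb_kR_k(a)\Big|\,db\,da\ \ge\ \frac12\int\max_kR_k.$$
The sets $\{a_1,\dots,a_k\in J,\ a_{k+1}\notin J\}$ for $1\le k<n$, together with $J^n$ for $k=n$, are disjoint. The integral of $R_k$ over the $k$-th set is at least $1/4$. Hence $n/8\le\beta^2\sqrt n$ for every $n$, a contradiction.

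*Step 3: $X$ is UMD.* By K-convexity, $\sup_n\kappa_n<\infty$. Apply (9) to $F=\sum_kz_kf_k(\omega)$, and also with the indices shifted by one. Write $d_k=\mathbb E_k-\mathbb E_{k-1}$, and let $\varepsilon_k$ be independent random signs. The contraction principle gives, for all $f_k\in L_2(\mathbb T^n;X)$,
$$\Big\|\sum_k\varepsilon_kd_kf_k\Big\|_2\le C\Big\|\sum_k\varepsilon_kf_k\Big\|_2.\tag{10}$$

Put $\rho_k=\operatorname{sign}\operatorname{Re}\omega_k$. A dyadic martingale $\sum_k\rho_kv_k(\rho_1,\dots,\rho_{k-1})$ is $\pi/2$ times the conditional expectation, given $\rho$, of the Hardy martingale $\sum_k\omega_kv_k$. Analytic UMD and the contraction principle therefore give, in both $X$ and $X^*$,
$$\Big\|\sum_k\rho_kv_k\Big\|_2\le C\Big\|\sum_k\varepsilon_k\rho_kv_k\Big\|_2.\tag{11}$$

We finish by duality, in the manner of [G2]. Let $\varphi$ be an $X^*$-valued function of $\rho$. By K-convexity,
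$$\Big\|\sum_k\varepsilon_kd_k\varphi\Big\|_2\le C\sup\Big|\sum_k\mathbb E\langle d_k\varphi,f_k\rangle\Big|=C\sup\Big|\mathbb E\Big\langle\varphi,\sum_kd_kf_k\Big\rangle\Big|.$$
The supremum is over $X$-valued functions $f_k$ of $\rho$ with $\|\sum_k\varepsilon_kf_k\|_2\le1$. By (11) in $X$ and then (10), the right side is at most $C\|\varphi\|_2$.

Together with (11) in $X^*$, this shows that dyadic martingale differences in $X^*$ are unconditional. Dyadic martingales suffice to test UMD, so $X^*$ and $X$ are UMD.

*Step 4: Kouba's question.* Every $H^1$-projective space is analytic UMD and GT [K, Theorems 3.4 and 4.3]. If $X$ and $X^*$ are $H^1$-projective, then $X$ is a K-convex GT space. An infinite-dimensional K-convex space contains uniformly complemented $\ell_2^n$'s (Figiel–Tomczak-Jaegermann; see [DJT, Chapter 19]). A GT space cannot, because $\pi_1(\mathrm{id}_{\ell_2^n})\ge\sqrt n$. Hence $\dim X<\infty$. ∎
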